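\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} #2\par\smallskip}
\newcommand{\Hy}{\mathbf H}
\newcommand{\g}{\mathfrak g}
\newcommand{\D}{\mathscr D}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\Ufin}{\mathscr U_{\rm fin}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}
\title[Flat connections over Bernoulli shifts]{A stochastic approach to flat connections over Bernoulli shifts of hyperbolic $3$-manifold groups}
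\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By driving an almost flat $SU(2)$-connection with a suitably correlated noise, we construct exactly flat connections on hyperbolic $3$-space as factors of i.i.d. We deduce that the Bernoulli shifts of every closed orientable hyperbolic $3$-manifold group carry cocycles which are not cohomologous to homomorphisms, with values in any prescribed non-abelian compact connected Lie group. As a consequence, no lattice in $PSL_2(\C)$ has a $\Ufin$-cocycle superrigid Bernoulli action or an $L^2$-rigid group factor, although all the $L^2$-Betti numbers of these lattices vanish.
\end{abstract}
\maketitle

\section*{Introduction}

We give a probabilistic construction of deformations for lattices in $PSL_2(\C)$, a class of groups with no $\ell^2$-cohomology from which to obtain them. In \cite{Da}, Dabrowski integrated closable derivations of finite von Neumann algebras by means of stationary free stochastic differential equations, and he proposed probability as a general source of deformations for Popa's deformation/rigidity theory. For a non-amenable group $\Gamma$, the basic input of his construction is an unbounded cocycle in $\ell^2(\Gamma)$, which exists exactly when $\beta_1^{(2)}(\Gamma)>0$. One would like to know whether this number decides the existence of such deformations.

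The question has two classical forms. The first concerns Peterson's $L^2$-rigidity \cite{Pe}, which asks that all deformations coming from derivations into coarse bimodules converge uniformly on the unit ball of $L\Gamma$. The second concerns Popa's cocycle superrigidity. Let $\Ufin$ be the class of closed subgroups of unitary groups of separable finite von Neumann algebras; it contains the compact metrizable groups. A probability measure preserving action $\Gamma\curvearrowright X$ is \emph{$\Ufin$-cocycle superrigid} if every measurable cocycle with values in such a group is cohomologous to a homomorphism, that is, has the form
\[
c(g,x)=\varphi(gx)^{-1}\rho(g)\varphi(x).
\]
Peterson and Sinclair \cite{PS} proved that, for non-amenable $\Gamma$,
\begin{equation}\label{chain}
\begin{aligned}
L\Gamma\text{ is $L^2$-rigid}\ &\Longrightarrow\ \Gamma\curvearrowright[0,1]^\Gamma\text{ is $\Ufin$-cocycle superrigid}\\
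&\Longrightarrow\ \beta_1^{(2)}(\Gamma)=0.
\end{aligned}
\end{equation}
They asked whether the second implication can be reversed, a problem which goes back to Popa (see \cite{BTD}).

The positive results include groups with property (T) and non-amenable products \cite{Po1,Po2}, as well as non-amenable inner amenable groups and lattices in products (see \cite{BTD}). Among lattices in non-compact simple Lie groups, only those of $PSL_2(\mathbb R)$ and its covers have $\beta_1^{(2)}>0$, so all the others were expected to be superrigid. The recent solutions of the free group factor problem and of the fixed price problem \cite{OA1,OA2} have shown the limits of $L^2$-Betti numbers in other directions, but do not concern these cocycles.

We show that this expectation fails for every hyperbolic $3$-manifold group. If $\Gamma$ is a torsion-free cocompact lattice in $PSL_2(\C)$, every non-trivial Bernoulli shift of $\Gamma$ has an $SU(2)$-valued cocycle which is not cohomologous to a homomorphism (Theorem \ref{cocycle}). For an arbitrary lattice in $PSL_2(\C)$, the first two properties in \eqref{chain} both fail (Corollary \ref{lattices}). Behind these statements is a stability theorem (Theorem \ref{main}): a factor of i.i.d.\ connection with uniformly small curvature is close to an exactly flat one, with a H\"older estimate.

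Let us describe the method. A cocycle is a random solution of the equation
\[
F=dA+\tfrac12[A\wedge A]=0
\]
on hyperbolic $3$-space. Up to gauge, the linearized equation has no $L^2$ solution. It has approximate ones, because $0$ lies in the spectrum of the Laplacian on $1$-forms, but for the same reason Newton's method cannot correct them. We use the quadratic term instead. If we add to $A$ a centered noise $a$ which is almost closed, the curvature hardly fluctuates, but it acquires the It\^o drift $\frac12\E[a\wedge a]$. When $|F|\le\sigma$, we find a noise of unit variance for which this drift is $-\kappa F$ up to an exact form and a small error, with $\kappa$ of order $\sigma^{-5/8}$. Since $\kappa$ is large, the curvature is absorbed before the connection has moved far. The noise also creates rare regions of larger curvature, and a second operation spreads these out.

Several ingredients have predecessors. Cancelling an error by the square of a perturbation is the principle of Nash's theorem \cite{Na}, and descent by small steps along negative directions of a Hessian is used in Subag's algorithm for spin glasses \cite{Su}. The size of $\kappa$ reflects the compensation in Jacobians found in \cite{CLMS}. Our treatment of rare regions rests on a pointwise form of Fr\k{a}czyk's theorem on sparse factors of i.i.d.\ \cite{Fr}, which is related to \cite{CI}; we include a proof. We prove nothing about abelian or countable targets.

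Section 1 introduces random connections. Section 2 contains the construction: after some geometric preliminaries we build the noise, analyze one stochastic step, control the uniform norm of the curvature, and iterate. Section 3 gives the application to cocycles. Section 4 treats general lattices and $L^2$-rigidity.

\tableofcontents

\section{Random connections}

Let $G=SU(2)$ be the group of unit quaternions and $\g$ the space of imaginary quaternions, both with the Euclidean norm. Until Section 4, $\Gamma$ is a torsion-free cocompact lattice in $PSL_2(\C)$, acting on hyperbolic $3$-space $\Hy$. We fix a bounded Borel fundamental domain $\D$ and a $\Gamma$-invariant triangulation of $\Hy$ by geodesic simplices. The vertices of each triangle $f=(v_0,v_1,v_2)$ are ordered in a $\Gamma$-invariant way.

Let $(X,\mu)=[0,1]^\Gamma$. A \emph{field} is a measurable function $h(x,s)$ of $x\in X$ and of a simplex $s$ of a given dimension, with $h(gx,gs)=h(x,s)$. We omit $x$ from the notation. We write $\int h$ for the sum of $\E\,h(s)$ over representatives of the finitely many orbits, and $\|h\|_n=(\int|h|^n)^{1/n}$.

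We shall use the mass transport principle: for a non-negative equivariant function of two simplices, or of two points of $\Hy$, it does not matter which variable is restricted to a fundamental domain when we integrate. To \emph{add a layer} means to replace $X$ by $X\times[0,1]^\Gamma$, which is isomorphic to $X$. Expectation over the new layer is denoted by $\E'$.

\begin{definition}
A \emph{connection} is a $G$-valued field $U$ on oriented edges with $U(w,v)=U(v,w)^{-1}$. We think of $U(v,w)$ as the transport from $w$ to $v$. Its \emph{curvature} is the $\g$-valued field $F$ given by
\[
\exp F(f)=U(v_0,v_1)U(v_1,v_2)U(v_2,v_0),\qquad |F(f)|\le\pi.
\]
The connection is \emph{flat} if $F=0$.
\end{definition}

For a flat connection, the transport $T_x(v,w)$ from $w$ to $v$ does not depend on the path. If $v_*$ is a base vertex, then
\begin{equation}\label{coc}
c(g,x)=T_x(g^{-1}v_*,v_*)
\end{equation}
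satisfies the cocycle identity $c(gh,x)=c(g,hx)c(h,x)$.

A \emph{cochain} is a $\g$-valued field $b$ on oriented edges with $b(w,v)=-\Ad U(w,v)\,b(v,w)$. It defines a new connection $e^bU$, whose value on $(v,w)$ is $\exp(b(v,w))U(v,w)$. On a triangle $f$ put
\begin{gather*}
b_1=b(v_0,v_1),\qquad b_2=\Ad U(v_0,v_1)\,b(v_1,v_2),\\
b_3=\Ad\big(U(v_0,v_1)U(v_1,v_2)\big)\,b(v_2,v_0),
\end{gather*}
and let $Db=b_1+b_2+b_3$ and $Qb=\frac12\sum_{i<j}[b_i,b_j]$. The curvature $F'$ of $e^bU$ is the logarithm of $e^{b_1}e^{b_2}e^{b_3}e^F$. Hence, for small $F$ and $b$,
\begin{equation}\label{BCH}
F'=F+Db+Qb+L_1(b)+L_2(b)+O(|b|^3),
\end{equation}
where $L_j$ is a homogeneous polynomial of degree $j$ in $(b_1,b_2,b_3)$ with coefficients $O(|F|)$.

The constants in $O(\cdot)$ and $\lesssim$ may depend on $\Gamma$, on the triangulation and on fixed exponents. They never depend on the connection or on the small parameter $\sigma$ used below.

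\section{Construction of a flat connection}

Throughout this section $\sigma>0$ is small and $U$ is a connection with $\|F\|_\infty\le\sigma$. All auxiliary objects are chosen measurably and equivariantly.

\subsection{Smooth connections and radial gauges}

We first interpolate $U$, by the usual construction of almost flat bundles \cite{CGM}. Let $F^\sharp(y)$ be the maximum of $|F|$ over the triangles within a suitable fixed distance of $y\in\Hy$.

\begin{lemma}\label{interp}
There is a $G$-bundle over $\Hy$, trivialized over the vertices, with a smooth connection $\nabla$ whose transport along the edges is $U$. On a ball of fixed radius around any point $y$, there is a gauge in which $\nabla=d+A$, where $A$ and its derivatives of order at most three are $O(F^\sharp(y))$.
\end{lemma}

\begin{proof}
Choose an equivariant family of smooth functions $\phi_v\ge0$ with $\sum_v\phi_v^2=1$, such that $\phi_v$ is supported in the open star of the vertex $v$. Put $U(v,v)=1$ and consider the self-adjoint quaternionic matrix
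\[
P(y)=\big(\phi_v(y)U(v,w)\phi_w(y)\big)_{v,w}.
\]
Only a bounded number of edges matter on the given ball. By simple connectivity, a change of gauge $U(v,w)\mapsto k_vU(v,w)k_w^{-1}$ makes $U=1+O(F^\sharp)$ on all of them. Then $P$ is $O(F^\sharp)$-close, with its derivatives, to the projection onto the unit vector $\sum_v\phi_v\delta_v$.

The top eigenspaces of $P$ therefore form a quaternionic line bundle, and we give it the connection induced by orthogonal projection. Projecting and normalizing $\sum_v\phi_v\delta_v$ gives the required gauge, since this section is parallel when $U=1$.

Over a vertex $v$ the line is spanned by $\delta_v$. Over an edge $(v,w)$ it is spanned by the parallel section $\phi_v\delta_v+\phi_w\delta_wU(w,v)$. This identifies the transport.
\end{proof}

From now on, forms take their values in the adjoint bundle. Let $\Omega=dA+\frac12[A\wedge A]$ be the curvature of $\nabla$. It is $O(F^\sharp)$, and so are its first two covariant derivatives. Integrals over a triangle are computed in the gauge of Lemma \ref{interp}, normalized at $v_0$.

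Given a $1$-form $a$ and an edge $(v,w)$ parametrized by $[0,1]$, let $a(s)\in\g$ be the value of $a$ on the velocity at time $s$, transported back to $v$. We define two cochains by
\[
\bar a(v,w)=\int_0^1a(s)\,ds,\qquad
h_a(v,w)=\frac12\iint_{s<s'}[a(s),a(s')]\,ds\,ds'.
\]
In the local gauge all transports are $1+O(F^\sharp)$. Stokes' theorem thus gives
\begin{equation}\label{stokes}
F(f)=\int_f\Omega+O\big((F^\sharp)^2\big),\qquad
D\bar a=\int_fd^\nabla a+O\big(F^\sharp\sup_f|a|\big).
\end{equation}

\begin{lemma}\label{quad}
Let $1\le R\le1/\sigma$. If $|a|\le m$ and $|d^\nabla a|\le m/R$ on $f$, then
\[
D\bar a=O(m/R),\qquad Q\bar a+Dh_a=\int_f\tfrac12[a\wedge a]+O(m^2/R).
\]
\end{lemma}

\begin{proof}
The first estimate follows from \eqref{stokes}. Up to $O(\sigma m^2)$, the left side of the second is the ordered integral $\frac12\iint_{s<s'}[a(s),a(s')]$ around $\partial f$, starting at $v_0$ and computed in the local gauge. The Poincar\'e lemma gives $a=d\phi+O(m/R)$ on $f$, with $\phi(v_0)=0$. For $d\phi$, the ordered integral is $\frac12\int_{\partial f}[\phi,d\phi]=\frac12\int_f[d\phi\wedge d\phi]$.
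\end{proof}

For $o\in\Hy$, the \emph{radial gauge} at $o$ is obtained by parallel transport along the geodesics issued from $o$. Let $A_o$ be the connection form in this gauge. It is the difference of $\nabla$ and a flat connection, so we regard it as a form with values in the adjoint bundle.

In polar coordinates $(r,\theta)$ at $o$, we have $A_o(\partial_r)=0$ and $\partial_rA_o=\iota_{\partial_r}\Omega$. If $d(o,y)=r$, it follows that
\begin{equation}\label{radial}
A_o(y)=\int_0^r\frac{\sinh\rho}{\sinh r}\,(\iota_{\partial_r}\Omega)_\rho\,d\rho,
\end{equation}
where the subscript denotes the value at radius $\rho$ on the segment $[o,y]$, transported to $y$. In particular,
\begin{equation}\label{bounded}
|A_o(y)|\lesssim\sup_{[o,y]}|\Omega|,\qquad d^\nabla A_o=\Omega+\tfrac12[A_o\wedge A_o].
\end{equation}
The first bound is uniform in $r$ because the space is negatively curved.

Write $A_o(r)$ for the restriction of $A_o$ to the sphere of radius $r$, seen in the radial gauge as a $\g$-valued form on the unit sphere $S^2$. Then
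\begin{equation}\label{angular}
|\nabla_{S^2}^jA_o(r)|\lesssim\sigma e^{(j+1)r},\qquad j=0,1,2.
\end{equation}
To see this, differentiate $A_o(r)=\int_0^r\iota_{\partial_r}\Omega\,d\rho$. At radius $\rho$, an angular coordinate field has length $O(e^\rho)$, and each angular covariant derivative costs a further factor $O(e^\rho)$. Ordinary derivatives differ from covariant ones by brackets with $A_o$, which are controlled by induction on $j$.

\subsection{Curvature as a covariance}

Put
\[
R=\sigma^{-3/4},\qquad\kappa=\frac{4\pi}{\sigma\sqrt R}=4\pi\sigma^{-5/8}.
\]
For a point $o$ and a triangle $f$, let
\[
w_o(f)=R^{-1}e^{-2d(o,f)}1_{\{d(o,f)\le4R\}}.
\]
Since spheres have area $4\pi\sinh^2r$, we have $\int_\Hy w_o(f)\,do\lesssim1$. The next result is the heart of the construction.

\begin{proposition}\label{cov}
There are smooth $1$-forms $a_{o,j}$, for $o\in\Hy$ and $1\le j\le9$, a smooth $1$-form $c$ with $|c|\lesssim\sigma$, and numbers $\Lambda_o(f)\ge1$, with the following properties.
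\begin{enumerate}
\item Put $m_o(f)=w_o(f)^{1/2}\Lambda_o(f)$. On $f$ we have $|a_{o,j}|\lesssim m_o(f)$ and $|d^\nabla a_{o,j}|\lesssim m_o(f)/R$.
\item For each fixed $n\ge2$, the field $f\mapsto\int_\Hy w_o(f)\Lambda_o(f)^n\,do$ has integral $O(1)$.
\item At every point,
\[
\sum_j\int_\Hy\tfrac12[a_{o,j}\wedge a_{o,j}]\,do=-\kappa(\Omega-d^\nabla c)+O(\kappa R\sigma^2).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\step{1}{Definition of the forms.}
Fix a smooth function $\psi\ge0$ supported in $(1,2)$, with integral $1$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, supported in $[R/2,4R]$ and equal to $1$ on $[R,3R]$, with $|\chi'|\lesssim1/R$. In polar coordinates and in the radial gauge at $o$, define
\[
\beta_o(r,\theta)=\int_0^r\frac{\psi(\rho/R)}{\sinh^2\rho}\,A_o(\rho)(\theta)\,d\rho .
\]
This $1$-form on $\Hy$ has no $dr$ component.

Let $\theta_1,\theta_2,\theta_3$ be the coordinate functions of $S^2\subset\mathbb R^3$. Every $1$-form $\beta$ on $S^2$ equals $\sum_i\langle\beta,d\theta_i\rangle d\theta_i$. Take a basis of $\g$ with $[e_{k+1},e_{k+2}]=e_k$, the indices being taken modulo $3$. We obtain
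\[
\beta_o=\sum_{k,i}e_ku_{ki}\,d\theta_i .
\]
By \eqref{angular}, each real function $u=u_{ki}$ has the form $u(r,\theta)=\int_0^rg_\rho(\theta)\,d\rho$, where $g_\rho=0$ for $\rho\notin[R,2R]$ and
\begin{equation}\label{grho}
|\nabla_{S^2}^jg_\rho|\lesssim\sigma e^{(j-1)\rho},\qquad j=0,1,2.
\end{equation}
Our nine forms, indexed by $j=(k,i)$, are
\[
a_{o,j}=\frac{\chi(r)}{\sqrt R}\left(e_{k+1}\frac{du_{ki}}{\sigma\sqrt R}-e_{k+2}\,d\theta_i\right).
\]
With $d$ computed in the radial gauge, they satisfy
\begin{equation}\label{wedge}
\sum_j\tfrac12[a_{o,j}\wedge a_{o,j}]=-\frac{\chi(r)^2}{\sigma R^{3/2}}\,d\beta_o .
\end{equation}

\step{2}{Proof of (1) and (2).}
Put
\[
\Lambda_o(y)=1+\frac1{\sigma\sqrt R}\sum_{k,i}|\nabla_{S^2}u_{ki}(y)|,\qquad\Lambda_o(f)=\sup_{y\in f}\Lambda_o(y).
\]
By \eqref{grho}, $|\partial_r\nabla_{S^2}u|\lesssim\sigma$ and $|\nabla^2_{S^2}u|\lesssim\sigma e^r$. So $\Lambda_o$ takes comparable values at points a bounded distance apart.

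On the support of $\chi$ we have $|d\theta_i|\lesssim e^{-r}$ and $|du|\lesssim\sigma\sqrt R\,e^{-r}\Lambda_o$. This proves the bound on $a_{o,j}$. The only terms in $d^\nabla a_{o,j}$ come from $\chi'$ and from the bracket with $A_o$. As $|A_o|\lesssim\sigma\le1/R$, we get (1).

For (2), we claim that
\begin{equation}\label{LP}
\|\nabla_{S^2}u(r,\cdot)\|_{L^n(S^2)}\lesssim\sigma\sqrt R
\end{equation}
uniformly in $r$ and $o$. Cover $S^2$ by finitely many coordinate squares. On one of them, let $E_l$ be the conditional expectation onto the dyadic squares of generation $l$, and let $\partial$ be a coordinate derivative. Integration by parts and \eqref{grho} give
\[
|E_l\partial g_\rho|\lesssim\sigma2^le^{-\rho},\qquad|\partial g_\rho-E_l\partial g_\rho|\lesssim\sigma2^{-l}e^\rho .
\]
Thus $|(E_{l+1}-E_l)\partial g_\rho|\lesssim\sigma\min(2^le^{-\rho},2^{-l}e^\rho)$. Integrating in $\rho$, we find
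\[
|E_0\partial u|\lesssim\sigma,\qquad|(E_{l+1}-E_l)\partial u|\lesssim\sigma\min(1,2^{-l}e^{2R}).
\]
The square function of this martingale is $O(\sigma\sqrt R)$, and Burkholder's inequality proves \eqref{LP}.

By mass transport, the integral in (2) is at most a constant times
\[
\E\int_\D do\int_0^{5R}\frac{e^{-2r}\sinh^2r}{R}\int_{S^2}\Lambda_o(r,\theta)^n\,d\theta\,dr .
\]
This is $O(1)$ by \eqref{LP}.

\step{3}{Three spherical averages.}
Fix $y\in\Hy$. Use the Hodge star to identify $2$-forms with vector fields, and let $B$ be the vector field corresponding to $\Omega$. For a unit vector $n\in T_y\Hy$, let $B_t(n)$ be the value of $B$ at $\exp_y(tn)$, transported back to $y$ along the geodesic. Averaging over $n$, define
\[
M_t=\avg\,\langle B_t,n\rangle n,\qquad N_t=\avg\,\big(B_t-\langle B_t,n\rangle n\big),
\]
and
\[
Y_r=\avg\,(dr\wedge A_o)(y),\qquad\text{where }o=\exp_y(rn).
\]
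In the last expression $dr$ is the differential of $d(o,\cdot)$, so it corresponds to $-n$ at $y$. Formula \eqref{radial} gives
\begin{equation}\label{YN}
Y_r=\int_0^r\frac{\sinh(r-t)}{\sinh r}N_t\,dt .
\end{equation}
The kernel is $e^{-t}+O(e^{t-2r})$. Hence $Y_r=Y_R+O(\sigma e^{-R})$ for $r\ge R$.

In the radial gauge at $y$, the Bianchi identity says that $\operatorname{div}B=O(\sigma^2)$. For $z\in T_y\Hy$, consider the function $\exp_y(sn)\mapsto\langle z,n\rangle$. Its gradient is the transport of $(z-\langle z,n\rangle n)/\sinh s$. Apply the divergence theorem to its product with $B$ on the ball of radius $t$, which has volume $O(\sinh^2t)$. The result is
\[
M_t=\frac1{\sinh^2t}\int_0^t\sinh s\,N_s\,ds+O(\sigma^2).
\]
In particular, $M_t=O(\sigma e^{-t}+\sigma^2)$. Moreover,
\[
\sinh s\,(\coth s-\coth R)=\frac{\sinh(R-s)}{\sinh R},
\]
so integration in $t$ and comparison with \eqref{YN} yield
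\begin{equation}\label{MY}
\int_0^RM_t\,dt=Y_R+O(R\sigma^2).
\end{equation}

Finally, let $c(y)$ be the average of $A_o(y)$ over all $o$ in the ball of radius $R$ around $y$. Then $|c|\lesssim\sigma$ by \eqref{bounded}. When we differentiate $c$, the integrand contributes $\Omega+O(\sigma^2)$, again by \eqref{bounded}. The motion of the ball contributes $-Y_R$ times the ratio of its area to its volume, and this ratio is $2+O(e^{-R})$. Therefore
\begin{equation}\label{Yc}
2Y_R=\Omega-d^\nabla c+O(\sigma^2).
\end{equation}

\step{4}{Proof of (3).}
We have
\[
d\beta_o=\int_0^r\frac{\psi(\rho/R)}{\sinh^2\rho}\,d_{S^2}A_o(\rho)\,d\rho+\frac{\psi(r/R)}{\sinh^2r}\,dr\wedge A_o .
\]
Here $\sinh^{-2}\rho\;d_{S^2}A_o(\rho)$ is $\langle B,\partial_r\rangle+O(\sigma^2)$ times the area form of $S^2$, with $B$ evaluated at radius $\rho$. At $y$, this area form corresponds to the vector $\partial_r/\sinh^2r$.

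We now integrate over $o=\exp_y(rn)$. The volume element cancels the factor $\sinh^{-2}r$, and we get
\begin{multline*}
\frac1{4\pi}\int_\Hy\chi^2\,d\beta_o(y)\,do
=\int\psi(\rho/R)\int_0^\infty\chi(\rho+t)^2M_t\,dt\,d\rho\\
+\int\psi(r/R)Y_r\,dr+O(R^2\sigma^2).
\end{multline*}
For $\rho\in[R,2R]$, the function $t\mapsto\chi(\rho+t)$ equals $1$ on $[0,R]$ and vanishes for $t\ge3R$. By Step 3, each of the two integrals on the right is $R\,Y_R+O(R^2\sigma^2)$. By \eqref{Yc}, the right side is thus $R(\Omega-d^\nabla c)+O(R^2\sigma^2)$. Substituting in \eqref{wedge} proves (3).
\end{proof}

\begin{remark}
The forms $d\theta_i$ have size $e^{-r}$ in every dimension. Only in dimension three do all large spheres carry comparable shares of their $L^2$-mass, and this is what lets a slowly varying cutoff produce almost closed forms. The cancellation \eqref{LP} is also essential. The trivial bound $\sigma R$ would give a noise whose fluctuations exceed its drift.
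\end{remark}

\subsection{The stochastic step}

We superpose the forms $a_{o,j}$ with independent signs.

\begin{proposition}\label{stoch}
Fix an even integer $p\ge4$ and $\gamma\in(0,1)$, and let $\sigma$ be small enough. Assume that
\[
\|F\|_\infty\le(1-\gamma)\sigma,\qquad\|F\|_p\ge\tfrac12\sigma^{21/20}.
\]
After adding a layer, there is a connection $U'$ whose curvature satisfies
\[
\|F'\|_\infty\le\sigma,\qquad\|F'\|_p^p\le(1-\sigma^{27/8})\|F\|_p^p .
\]
Moreover, for every connection $U_0$ which does not depend on the new layer,
\[
\|U'-U_0\|_2^2\le\|U-U_0\|_2^2+O(\sigma^4).
\]
\end{proposition}

\begin{proof}
Use the new layer to choose, independently for $g\in\Gamma$, a uniform point $o_g\in g\D$ and nine uniform signs $\varepsilon_{g,j}$. Define the cochains
\[
\xi=\operatorname{vol}(\D)^{1/2}\sum_{g,j}\varepsilon_{g,j}\,\bar a_{o_g,j},\qquad
\zeta=\sum_j\int_\Hy h_{a_{o,j}}\,do-\kappa\bar c .
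\]
Put $S(f)^2=\int_\Hy m_o(f)^2\,do$ and $\tilde S(f)^2=\sum_gm_{o_g}(f)^2$. Both $\int w_o(f)\,do$ and $\sum_gw_{o_g}(f)$ are uniformly bounded. By Jensen's inequality and Proposition \ref{cov}(2), $S$ and $\tilde S$ are therefore $O(1)$ in every $L^n$ with $n<\infty$. Khintchine's inequality, Proposition \ref{cov}(1) and Lemma \ref{quad} then give
\begin{equation}\label{moments}
\|\xi\|_n+\|\zeta\|_n\lesssim1,\qquad\|D\xi\|_n\lesssim1/R .
\end{equation}

We have $\E'\xi=0$. Independence of the signs gives $\E'Q\xi=\sum_j\int_\Hy Q\bar a_{o,j}\,do$. By Lemma \ref{quad}, Proposition \ref{cov}(3) and \eqref{stokes},
\begin{equation}\label{drift}
\E'Q\xi+D\zeta=-\kappa F+O(\kappa R\sigma^2+S^2/R).
\end{equation}

Let $t=\sigma^2$. Let $b$ equal $t\xi+t^2\zeta$ on the edges where this has norm at most $\sigma^{3/2}$, and $0$ on the other edges. By \eqref{moments}, the probability of truncating a given edge is smaller than any fixed power of $\sigma$. Set $U'=e^bU$. Then
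\[
\|F'\|_\infty\le(1-\gamma)\sigma+O(\sigma^{3/2})\le\sigma.
\]

By \eqref{BCH}, the increment $\Delta=F'-F$ equals $t\Delta_1+t^2\Delta_2+\Delta_3$, where
\[
\Delta_1=D\xi+L_1(\xi),\qquad\Delta_2=Q\xi+D\zeta+L_2(\xi)+L_1(\zeta),\qquad\|\Delta_3\|_p\lesssim t^3 .
\]
The coefficients of $L_1$ and $L_2$ are $O(\sigma)$, and $\sigma\le1/R$. Also $\kappa R\sigma^2=4\pi\sigma^{5/8}$ and $1/R=\sigma^{3/4}$. So \eqref{moments} and \eqref{drift} show that
\[
\E'\Delta_1=0,\qquad\|\E'\Delta_2+\kappa F\|_p\lesssim\sigma^{5/8},\qquad\|\Delta\|_p\lesssim t\sigma^{3/4}.
\]
Write $\eta=\|F\|_p$, and note that $\|\Delta\|_p\le\eta$. Taylor's formula and H\"older's inequality give
\begin{align*}
\|F'\|_p^p&\le\eta^p+p\int|F|^{p-2}\langle F,\Delta\rangle+O\big(\eta^{p-2}\|\Delta\|_p^2\big)\\
&\le\eta^p\Big(1-p\kappa t^2+t^2\,O\big(\sigma^{5/8}\eta^{-1}+\sigma^{3/2}\eta^{-2}\big)\Big).
\end{align*}
The last two errors are $O(\sigma^{-17/40})$ and $O(\sigma^{-24/40})$, whereas $\kappa=4\pi\sigma^{-25/40}$. Since $\kappa t^2=4\pi\sigma^{27/8}$, the stated decrease follows.

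Finally, $|U'-U_0|^2=2-2\operatorname{Re}(e^bUU_0^{-1})$ and $\|e^b-1-t\xi\|_1\lesssim t^2$. The term in $\xi$ has mean zero, which proves the last assertion.
\end{proof}

\subsection{Sparse sets}

The stochastic step lowers $\|F\|_p$, but it may raise $\|F\|_\infty$. We shall flatten the connection near the rare triangles where the curvature is large. This requires a slowly varying choice of centers for the radial gauge.

The next lemma is a pointwise form of the approximate hyperfiniteness of sparse factors of i.i.d., due to Fr\k{a}czyk \cite{Fr}. The idea is to locate the information carried by a rare event. We do this with F\"ollmer's drift \cite{Fo}.

\begin{lemma}\label{sparse}
For every $\vartheta>0$ there are $\delta>0$ and $\ell<\infty$ with the following property. Let $Z$ be a random set of vertices whose indicator is a field with $\int1_Z\le\delta$. Then there is an equivariant measurable family $(\lambda_v)_{v\in Z}$ of finitely supported probability measures on $\Hy$ such that:
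\begin{itemize}
\item $\lambda_v$ is supported within distance $\ell$ of $v$;
\item $\|\lambda_v-\lambda_w\|_1\le\vartheta$ whenever $v,w\in Z$ are adjacent.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B=\{x:Z(x)\cap\D\ne\emptyset\}$, so that $\mu(B)\le\delta$. Let $\Sigma$ be the finite set of $s\in\Gamma$ such that some vertex in $s\D$ is adjacent to a vertex in $\D$. For a measurable map $\lambda:B\to\Prob(\Gamma)$, put
\[
J_\lambda(x,s)=\|\lambda(x)-s\lambda(s^{-1}x)\|_1,\qquad s\in\Sigma,\quad x\in B\cap sB .
\]
It suffices to find a finite set $\Sigma'$, depending only on $\vartheta$, and a map $\lambda:B\to\Prob(\Sigma')$ with $J_\lambda\le\vartheta$ almost everywhere. Indeed, for $v\in Z\cap g\D$ we then let $\lambda_v$ be the image of $g\lambda(g^{-1}x)$ under an orbit map $\Gamma\to\Hy$.

\step{1}{An estimate on average.}
Let $\nu_s\ll\mu$, for $s\in\Sigma$, be positive measures carried by $B\cap sB$, with total masses satisfying $\sum_s|\nu_s|=1$. We show that, if $\delta$ is small enough in terms of $\vartheta$ alone, there is $\lambda:B\to\Prob(\Gamma)$ with
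\begin{equation}\label{average}
\sum_s\int J_\lambda(x,s)\,d\nu_s(x)\le\vartheta/2 .
\end{equation}

Identify the base of the Bernoulli shift with Wiener space, so that $X$ carries independent Brownian motions $(W_g(t))_{g\in\Gamma,\,t\in[0,1]}$. Let $\nu\ll\mu$ be a probability measure. By martingale representation and Girsanov's theorem, it has a predictable drift $u^\nu(x)\in L^2(\Gamma\times[0,1])$. This means that $W-\int u^\nu$ is a Brownian motion under $\nu$, and
\[
\frac{d\nu}{d\mu}=\exp\Big(\int u^\nu\,dW-\tfrac12\|u^\nu\|^2\Big)\qquad\nu\text{-a.e.}
\]
The assignment $\nu\mapsto u^\nu$ is equivariant. We use two facts.

(a) If $\nu'\le C\nu$ is a probability measure, then $\int\|u^{\nu'}-u^\nu\|^2\,d\nu'\le2\log C$. Indeed, up to any stopping time, the logarithm of the density of $\nu'$ with respect to $\nu$ is at most $\log C$. Under $\nu'$ it is a local martingale plus $\frac12\int|u^{\nu'}-u^\nu|^2$. Localize and take expectations.

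(b) If $\nu$ is carried by $B$, then $\nu(\|u^\nu\|^2<T)\le(e^T\delta)^{1/2}$. Indeed, the density martingale stopped when $\int|u^\nu|^2$ reaches $T$ has second moment at most $e^T$ under $\mu$. Apply the Cauchy--Schwarz inequality on $B$.

Take $\nu=\frac12\sum_s(\nu_s+s^{-1}_*\nu_s)$ and $u=u^\nu$. Set
\[
\lambda(x)(g)=\|u(x)\|^{-2}\int_0^1|u(x)(g,t)|^2\,dt,
\]
and define $\lambda(x)$ arbitrarily where this is undefined. Apply (a) to $\nu_s/|\nu_s|$ and to its translate by $s^{-1}$. By equivariance of the drift,
\[
\int\|u(x)-s\,u(s^{-1}x)\|\,d\nu_s\le2|\nu_s|\sqrt{2\log(2/|\nu_s|)}\le4 .
\]
If both $\|u(x)\|^2$ and $\|u(s^{-1}x)\|^2$ are at least $T$, then
\[
J_\lambda(x,s)\le4T^{-1/2}\|u(x)-s\,u(s^{-1}x)\|.
\]
In all cases $J_\lambda\le2$. By (b), the left side of \eqref{average} is at most $16|\Sigma|T^{-1/2}+4(e^T\delta)^{1/2}$. Choose first $T$, then $\delta$.

\step{2}{Bounded supports and a pointwise estimate.}
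Hyperbolic groups have property A \cite{Yu}. So there are a finite set $\Sigma'$ and measures $\pi_g\in\Prob(g\Sigma')$ with $\|\pi_g-\pi_{gs}\|_1\le\vartheta/2$ for all $g\in\Gamma$ and $s\in\Sigma$. Put
\[
\lambda'(x)=\sum_h\lambda(x)(h)\,h\pi_{h^{-1}}\in\Prob(\Sigma').
\]
Since
\[
s\lambda'(s^{-1}x)=\sum_h\big(s\lambda(s^{-1}x)\big)(h)\,h\pi_{h^{-1}s},
\]
we have $J_{\lambda'}\le J_\lambda+\vartheta/2$.

Thus, for every family $(\nu_s)$, some map $\lambda':B\to\Prob(\Sigma')$ satisfies $\sum_s\int J_{\lambda'}\,d\nu_s\le\vartheta$. These maps form a weak$^*$ compact convex subset of $L^\infty(B;\mathbb R^{\Sigma'})$. The integral is convex and weak$^*$ lower semicontinuous in $\lambda'$, and affine in $(\nu_s)$. By the minimax theorem, one map works for all families $(\nu_s)$. For this map, $J_{\lambda'}\le\vartheta$ almost everywhere.
\end{proof}

\subsection{Control of the uniform norm}

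We say that a connection satisfies $(P_\sigma)$ if
\[
\|F\|_\infty\le\sigma\qquad\text{and}\qquad\|F\|_p\le\sigma^{21/20}.
\]
The exponent $p$ is fixed once and for all by the next proposition.

\begin{proposition}\label{restore}
There are an even integer $p\ge4$ and $\gamma\in(0,1/4]$ such that the following holds for small $\sigma$. If $U$ satisfies $(P_\sigma)$, there is a connection $U'$ with
\[
\|F'\|_\infty\le(1-\gamma)\sigma,\qquad\|F'\|_p^p\le(1+\sigma^5)\|F\|_p^p,
\]
and
\[
\|U'-U\|_1\lesssim\sigma^7,\qquad\|U'-U\|_2\lesssim\|F\|_p .
\]
\end{proposition}

\begin{proof}
Put $q=240$ and $s_0=\sigma^{1/40}$. On triangles, let $s=|F|/\sigma$ and $\tau=s^q1_{\{s>s_0\}}$. We shall choose a small number $\vartheta$, then $p\ge q$, and only then restrict $\sigma$. By $(P_\sigma)$,
\begin{equation}\label{rare}
\int1_{\{s>s_0\}}\le\sigma^{p/40}\le\sigma^6 .
\end{equation}

\step{1}{A pointwise estimate.}
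Let $\operatorname{dist}$ be the distance in the $1$-skeleton, and define
\[
\tilde\tau(v)=\max_f\tau(f)\big(1-\vartheta\operatorname{dist}(v,f)\big)_+ .
\]
Let $Z$ be the set of vertices within distance $1+1/\vartheta$ of a triangle with $\tau>0$. By \eqref{rare}, Lemma \ref{sparse} applies to $Z$ when $\sigma$ is small. Put $n_v=\tilde\tau(v)\lambda_v$ for $v\in Z$, and $n_v=0$ otherwise. Define a cochain by
\[
b(v,w)=-\sum_o\frac{n_v(o)+n_w(o)}2\,\bar A_o(v,w),
\]
and let $U'=e^bU$.

Let $s^*(f)$ be the maximum of $s$ over the triangles within a large distance of $f$. This distance depends only on $\vartheta$. We take it large enough to cover all the triangles which enter the definition of $b$ on $\partial f$, including those which control $\Omega$ on the segments from the centers $o$. In the rest of this step, the implied constants are independent of $\vartheta$.

For vertices $v,w$ of $f$ we have
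\[
\tau(f)\le\tilde\tau(v)\le(s^*)^q\le1,\qquad\|n_v-n_w\|_1\le2\vartheta(s^*)^q .
\]
For every center $o$ involved, \eqref{bounded} and \eqref{stokes} give
\[
|\bar A_o|\lesssim\sigma s^*\ \text{ on }\partial f,\qquad D\bar A_o(f)=F(f)+O\big((\sigma s^*)^2\big).
\]
Hence $|b|\lesssim\sigma(s^*)^{q+1}$ on $\partial f$. By \eqref{BCH},
\[
F'(f)=(1-\tilde\tau(v_0))F(f)+O\big((\vartheta+\sigma)\sigma(s^*)^{q+1}\big).
\]
We can therefore fix $\vartheta$ so that, for $\sigma\le\vartheta$, the field $s'=|F'|/\sigma$ satisfies
\begin{equation}\label{pointwise}
s'\le s-s^{q+1}1_{\{s>s_0\}}+\tfrac12(s^*/4)^{q+1}.
\end{equation}

\step{2}{The two norms.}
We apply \eqref{pointwise} in three cases.
\begin{itemize}
\item If $s\ge s^*/4$ and $s>s_0$, then $s'\le s-\frac12s^{q+1}$. So $(s')^p\le s^p-\frac12s^{p+q}$.
\item If $s\ge s^*/4$ and $s\le s_0$, then $s'\le s(1+s_0^q)$. Also $s^{p+q}\le s_0^qs^p$.
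\item If $s<s^*/4$, then $s'\le s^*/2$, and so $(s')^p\le s^p+p2^{-p}(s^*)^{p+q}$. Also $s^{p+q}\le4^{-p}(s^*)^{p+q}$.
\end{itemize}
In every case $s'\le1-\gamma$, where $1-\gamma$ is the larger of $\frac34$ and $\max_{0\le s\le1}(s-\frac12s^{q+1})$. In every case we also have, for small $\sigma$,
\[
(s')^p\le(1+3ps_0^q)s^p-\tfrac12s^{p+q}+p2^{1-p}(s^*)^{p+q}.
\]

By mass transport, $\int(s^*)^n\le N\int s^n$ for all $n$. Here $N$ bounds the number of triangles in the maximum defining $s^*$, and it depends only on $\vartheta$. Choose an even $p\ge q$ with $Np2^{1-p}\le\frac12$. Since $s_0^q=\sigma^6$, we get
\[
\int(s')^p\le(1+3p\sigma^6)\int s^p\le(1+\sigma^5)\int s^p.
\]

Finally, $\|b\|_1\lesssim\sigma\int s^{q+1}\lesssim\sigma^7$ by \eqref{rare}, and $\|b\|_2\lesssim\|\sigma s^*\|_2\lesssim\|F\|_p$.
\end{proof}

\subsection{Summary of construction}

Alternating the two operations gives our stability theorem.

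\begin{theorem}\label{main}
There are constants $p<\infty$, $\sigma_0>0$ and $C$ with the following property. For every connection $U$ over $X$ with $\|F\|_\infty\le\sigma_0$, there is a flat connection $U_\infty$ over $X\times X$ such that
\[
\|U_\infty-U\|_2\le C\,\|F\|_p^{1/4}.
\]
\end{theorem}

\begin{proof}
Take $p$ and $\gamma$ from Proposition \ref{restore}. Let $\sigma_0$ be small and put $\sigma_n=(1-\gamma)^n\sigma_0$.

\step{1}{From $(P_\sigma)$ to $(P_{(1-\gamma)\sigma})$.}
Start with a connection satisfying $(P_\sigma)$ and apply Proposition \ref{restore}. If the result satisfies $(P_{(1-\gamma)\sigma})$, stop. Otherwise its curvature has $L^p$-norm larger than $((1-\gamma)\sigma)^{21/20}\ge\frac12\sigma^{21/20}$, and we apply Proposition \ref{stoch}. Together, the two operations multiply $\|F\|_p^p$ by at most
\[
(1+\sigma^5)(1-\sigma^{27/8})\le1-\tfrac12\sigma^{27/8}.
\]
So $(P_\sigma)$ holds again, and we repeat.

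The procedure stops after $O(\sigma^{-27/8})$ rounds. Each round increases the squared $L^2$-distance from the starting connection by $O(\sigma^4)$. For the first operation, this follows from the $L^1$ estimate in Proposition \ref{restore}, because connections are bounded. The total distance is therefore $O(\sigma^{5/16})$.

\step{2}{Passage to the limit.}
Let $\eta=\|F\|_p$. If $\eta>\sigma_0^{21/20}$, the trivial connection will do, for $C$ large. If $\eta=0$, there is nothing to prove. Otherwise $U_0=U$ satisfies $(P_{\sigma_0})$, and Step 1 gives connections $U_n$ satisfying $(P_{\sigma_n})$, with
\[
\|U_{n+1}-U_n\|_2\lesssim\sigma_n^{5/16}.
\]
They converge in $L^2$ to a connection $U_\infty$, which is flat. The countably many layers that were added form one more copy of $X$.

Let $n_0$ be the first integer with $\sigma_{n_0+1}^{21/20}<2\eta$. We may assume that $\prod_n(1+\sigma_n^5)\le2$. Then each stage $n<n_0$ stops after a single application of Proposition \ref{restore}, and moves the connection by $O(\eta)$. Since $n_0\lesssim\log(1/\eta)$ and $\sigma_{n_0}\lesssim\eta^{20/21}$, we conclude that
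\[
\|U_\infty-U\|_2\lesssim\eta\log(1/\eta)+\eta^{25/84}\lesssim\eta^{1/4}.\qedhere
\]
\end{proof}

\section{Application to cocycle superrigidity}

We now apply Theorem \ref{main} to an abelian connection which is far from every gauge transform of a constant connection, and much closer to being flat.

We use one classical fact: $0$ belongs to the spectrum of the combinatorial Laplacian on $\ell^2$ $1$-cochains of our triangulation of $\Hy$ \cite[Theorems 2.68 and 5.12]{Lu}. Since $\Gamma$ is non-amenable, this Laplacian is bounded below on the exact cochains. So there are real $\ell^2$ $1$-cochains $\alpha$ with $\|\alpha\|_2=1$, $d^*\alpha=0$ and $\|d\alpha\|_2$ arbitrarily small.

\begin{theorem}\label{cocycle}
Let $\Gamma$ be the fundamental group of a closed orientable hyperbolic $3$-manifold, and let $K$ be a non-abelian compact connected Lie group. Every Bernoulli shift of $\Gamma$ with non-trivial base admits a $K$-valued cocycle which is not cohomologous to a homomorphism.
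\end{theorem}

\begin{proof}
Embed $K$ in a unitary group $U(n)$ and choose a non-trivial continuous homomorphism $\iota:G\to K$. Choose $e\in\g$ with $d\iota(e)\ne0$. Let $\delta>0$ be small. The constants below do not depend on $\delta$.

\step{1}{The flat connection.}
Take $\alpha$ as above with $\|d\alpha\|_2\le\delta^8$. With independent uniform signs $\varepsilon_g$, let
\[
\omega=\sum_{g\in\Gamma}\varepsilon_g\,g\alpha .
\]
This real field on edges is centered, $\|\omega\|_2=1$, and $d^*\omega=0$. By Khintchine's inequality, $\|\omega\|_r\lesssim1$ and $\|d\omega\|_r\lesssim\delta^8$ for every $r<\infty$.

Let $\omega'=\omega1_{\{|\omega|\le\delta^{-1/2}\}}$. By Markov's inequality, $\|\omega-\omega'\|_r\lesssim\delta^8$. The connection $\exp(\delta\omega'e)$ has curvature $\delta(d\omega')e$. This is $O(\delta^{1/2})$ in $L^\infty$ and $O(\delta^8)$ in $L^p$. Theorem \ref{main} gives a flat connection $U$ at distance $O(\delta^2)$ from it, so that
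\begin{equation}\label{expand}
\|\iota(U)-1-\delta\omega\,d\iota(e)\|_2\lesssim\delta^2 .
\end{equation}
Because $\Gamma$ contains a non-abelian free group, all its non-trivial Bernoulli shifts factor onto each other \cite{Bo}. We pull $U$ and $\omega$ back to the given shift, and define the cocycle $c$ by \eqref{coc}.

\step{2}{A trivializing gauge would be close to a constant.}
Assume that $\iota c(g,x)=\varphi(gx)^{-1}\rho(g)\varphi(x)$, with $\varphi$ and the homomorphism $\rho$ taking values in $U(n)$. Let $v_j$ be representatives of the orbits of vertices, including $v_*$. Define a field on vertices by
\[
\Phi(x,g^{-1}v_j)=\varphi(gx)\,\iota T_{gx}(v_*,v_j).
\]
For an edge $(v,w)=(g^{-1}v_i,h^{-1}v_j)$, formula \eqref{coc} gives
\[
W(v,w):=\Phi(v)\,\iota U(v,w)\,\Phi(w)^{-1}=\rho(gh^{-1}),
\]
which does not depend on $x$. By \eqref{expand}, $\|\Phi(v)-W(v,w)\Phi(w)\|_2\lesssim\delta$. The same estimate then holds for $\Psi=\Phi-\E\Phi$.

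Follow a fixed path from $g^{-1}v_*$ to $v_*$, for each $g$ in a finite generating set. We find that $\Psi(v_*)$ is $O(\delta)$-invariant under the tensor product of $\rho$ with the Koopman representation on functions of mean zero. By Fell's absorption principle, this tensor product is a multiple of the regular representation. As $\Gamma$ is non-amenable, $\|\Psi(v_*)\|_2\lesssim\delta$. Following paths to the other vertices $v_j$ gives $\|\Psi\|_2\lesssim\delta$.

Each $\E\Phi(v)$ is therefore within $O(\delta)$ of a unitary matrix $u_v$, depending only on the orbit of $v$. Replace $\Phi(v)$ by $u_v^{-1}\Phi(v)$ and $W(v,w)$ by $u_v^{-1}W(v,w)u_w$. We now have
\[
\Phi=1+Y,\qquad\|Y\|_2\lesssim\delta,\qquad\|Y\|_\infty\lesssim1,\qquad W=1+O(\delta),
\]
and $W$ is still deterministic.

\step{3}{The contradiction.}
Since $\Phi$ is unitary, $Y^*=-Y+O(|Y|^2)$. Hence
\[
\iota U(v,w)=W(v,w)+Y(w)-Y(v)+O\big(\delta^2+|Y(v)|^2+|Y(w)|^2\big).
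\]
Multiply by $\omega(v,w)$ and integrate. The term $W$ contributes $0$ because $\omega$ is centered. The term $Y(w)-Y(v)$ contributes $0$ by mass transport, because $d^*\omega=0$. The error contributes at most a constant times
\[
\delta^2+\|\omega\|_3\|Y\|_3^2\lesssim\delta^{4/3}.
\]
On the other hand, \eqref{expand} gives $\int\omega\,\iota(U)=\delta\,d\iota(e)+O(\delta^2)$. This is impossible for small $\delta$.
\end{proof}

\begin{remark}
Theorem \ref{cocycle} applies in particular to manifolds which fiber over the circle. So the existence of an infinite, finitely generated normal subgroup of infinite index does not imply Bernoulli cocycle superrigidity, even for torsion-free hyperbolic groups.
\end{remark}

\section{General lattices and Popa's deformation/rigidity techniques}

We use $L^2$-rigidity in the form given in \cite{PS}. A tracial von Neumann algebra $N$ is \emph{$L^2$-rigid} if the following holds for every tracial inclusion $N\subset M$ and every closable real derivation $\partial$ of $M$ whose target embeds, as an $N$-$N$ bimodule, into a multiple of the coarse bimodule: the semigroup $\exp(-t\partial^*\bar\partial)$ converges to the identity uniformly in $\|\cdot\|_2$ on the unit ball of $N$ as $t\to0$.

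We also recall two results from Bowen and Tucker-Drob \cite{BTD}. Let $L$ be a compact metrizable group. For a countably infinite group $\Lambda$, put $X=[0,1]^\Lambda$. Call $\Lambda$ \emph{Bernoulli $L$-superrigid} if, for every probability measure preserving action $\Lambda\curvearrowright Y$, every $L$-valued cocycle over $Y\times X$ is cohomologous to a cocycle over $Y$.
\begin{enumerate}
\item[(A)] This property is invariant under measure equivalence.
\item[(B)] (The untwisting lemma of Popa and Furman.) A cocycle $c$ over $Y\times X$ is cohomologous to a cocycle over $Y$ as soon as its two lifts to $Y\times X\times X$ are cohomologous.
\end{enumerate}

\begin{corollary}\label{lattices}
Let $\Lambda$ be any lattice in $PSL_2(\C)$. The Bernoulli action $\Lambda\curvearrowright[0,1]^\Lambda$ is not $\Ufin$-cocycle superrigid, and the factor $L\Lambda$ is not $L^2$-rigid.
\end{corollary}

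\begin{proof}
The group $\Lambda$ is measure equivalent to a torsion-free cocompact lattice. By Theorem \ref{cocycle} and (A), there are an action $\Lambda\curvearrowright Y$ and a cocycle $c:\Lambda\times Y\times X\to U(2)$ which is not cohomologous to a cocycle over $Y$.

Let $N=M_2(L^\infty(Y))\rtimes\Lambda$, with canonical unitaries $u_g$. The formula
\[
\hat c(g,x)=u_g\,c(g,\cdot,x)
\]
defines a cocycle over $X$ with values in the unitary group of $N$. Assume that $\hat c(g,x)=\varphi(gx)^{-1}\rho(g)\varphi(x)$. Then $V(x,x')=\varphi(x)^{-1}\varphi(x')$ satisfies
\[
V(gx,gx')=u_g\,c(g,\cdot,x)\,V(x,x')\,c(g,\cdot,x')^{-1}u_g^{-1}.
\]
Write $V=\sum_hV_hu_h$. The norms of the coefficients $V_h$ in $L^2(Y\times X\times X)$ are square summable, and the last identity shows that they are constant on conjugacy classes. By Borel's density theorem, $\Lambda$ has no non-trivial finite conjugacy class. So $V=V_e$ is a $U(2)$-valued function on $Y\times X\times X$, and it makes the two lifts of $c$ cohomologous. By (B), this contradicts the choice of $c$.

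Thus $\hat c$ is not cohomologous to a homomorphism. The second assertion follows from the first implication in \eqref{chain}.
\end{proof}

All the $L^2$-Betti numbers of these lattices vanish \cite{Lu}. Corollary \ref{lattices} nevertheless provides a tracial inclusion $L\Lambda\subset M$ and a closable real derivation of $M$, with values in a sub-bimodule of a multiple of the coarse $L\Lambda$-bimodule, whose semigroup is not uniform on the unit ball of $L\Lambda$. The Markov dilation of this semigroup constructed in \cite{Da} is then a stochastic deformation by $*$-homomorphisms which is not uniform on $L\Lambda$ either.

\end{document}
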